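# Rational points on rationally connected varieties over function fields with large constant field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Brauer–Manin obstruction is the only obstruction to the Hasse principle for all separably rationally connected varieties of bounded complexity over global function fields of large characteristic. For a fixed variety, we show that every point of the Brauer–Manin set can be approximated after all sufficiently large constant field extensions, with a possible restriction at the characteristic. The main tool is a description of the stable components of spaces of sections with prescribed jets, allowing arbitrary bad reduction.

## 1. Results

Let $B$ be a smooth projective geometrically connected curve over a field $k$, and put $K=k(B)$. Let $X\subset\mathbb P^N_K$ be smooth, projective and separably rationally connected (SRC), of dimension $n\ge1$. Write $\bar X=X_{\bar K}$.

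Call $k$ *procyclic* if it is perfect and its absolute Galois group is procyclic and torsion-free. Examples are algebraic extensions of $\mathbb F_p$, pseudo-finite fields, and $\mathbb C((t))$. For such $k$ and a closed point $v\in B$, the residue map identifies $\operatorname{Br}K_v$ with $H^1(k(v),\mathbb Q/\mathbb Z)$. Summing corestrictions gives the Brauer–Manin pairing and the set
$$X(\mathbf A_K)^{\rm Br}\subset\prod_vX(K_v).$$
For finite $k$, the function field form of Colliot-Thélène's conjecture [CT] predicts that $X(K)$ is dense in this set.

### Previous results

- For rational points over global function fields, results were known for special classes. These include homogeneous spaces under hypotheses on the stabilizer [DH], and cubic hypersurfaces of dimension at least 4 in characteristic at least 7 [Ti].
- For $k=\mathbb C((t))$, the Brauer–Manin obstruction is insufficient. Gambardella and Nguyễn Mạnh Linh [GL] show that a toric refinement suffices for homogeneous spaces with connected or abelian stabilizers.
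- For general SRC varieties and finite $k$, the best result concerns zero-cycles. Tian and Xu [TX] prove the cohomological local–global principle for them away from $p$, assuming a smooth projective total space.
- Kollár and Szabó [KS] construct rational curves through given points of an SRC variety over a large finite field.
- For algebraically closed $k$, the question is the weak approximation conjecture of [HT]. It was recently proved over $\mathbb C$ (see [Wu]). Starr and Tian have announced a proof in all characteristics (see [CaT]).

### New results

Let $\mathcal X\subset B\times\mathbb P^N$ be the closure of $X$. For an adelic point $x=(x_v)$ and an effective divisor $\mathfrak d$ on $B$, let $\operatorname{Sec}(x,\mathfrak d)$ be the $k$-scheme of sections of $\mathcal X\to B$ that agree with $x$ on $\mathfrak d$. Its $k$-points are the points of $X(K)$ congruent to $x$ modulo $\mathfrak d$.

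The *torsion order* of $\bar X$ is the least $t\ge1$ for which there is a rational equivalence
$$t\,\Delta_{\bar X}=t\,(\bar X\times \mathrm{pt})+\Gamma \tag{1}$$
with $\Gamma$ supported on $D\times\bar X$ for some divisor $D$. It exists by [BS]. Call $X$ *tame* if $\operatorname{char}k\nmid t$. This always holds in characteristic $0$. It holds in every characteristic if $\bar X$ is rational, since then $t=1$.

**Theorem A.** *Let $k$ be procyclic, $x\in X(\mathbf A_K)^{\rm Br}$, and $\mathfrak d$ an effective divisor. If $X$ is tame, then $\operatorname{Sec}(x,\mathfrak d)$ contains a geometrically irreducible $k$-variety. Otherwise the same holds over a finite extension of $k$ whose degree is a power of $p=\operatorname{char} k$.*

Say that $X/K$ has *complexity at most $c$* if $B\subset\mathbb P^c$, and some closed subscheme of $B\times\mathbb P^c$ with generic fibre $X$, are defined by equations of degree at most $c$.

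**Theorem B.** *For every $c$ there is $p_0(c)$ with the following property. Let $k$ be a finite field of characteristic at least $p_0(c)$, and let $X/K$ be SRC of complexity at most $c$. Then*
$$X(\mathbf A_K)^{\rm Br}\neq\varnothing\ \Longrightarrow\ X(K)\ne\varnothing .$$
*More precisely, for $x\in X(\mathbf A_K)^{\rm Br}$ and $\deg\mathfrak d\le c$, some rational point is congruent to $x$ modulo $\mathfrak d$. In the same range, all smooth Fano complete intersections of dimension at least $3$ satisfy the Hasse principle.*

**Corollary C.**

1. *Let $k=\mathbb F_q$, $x\in X(\mathbf A_K)^{\rm Br}$, and let $\mathfrak d$ be effective. For all sufficiently large $r$, some point of $X(\mathbb F_{q^r}(B))$ is congruent to $x$ modulo $\mathfrak d$. If $X$ is not tame, we also require $r$ to be divisible by a suitable power of $p$.*
2. *Let $k$ be pseudo-finite, or infinite and algebraic over $\mathbb F_p$. Assume that $X$ is tame or that $k$ has no extension of degree $p$. Then $X(K)$ is dense in $X(\mathbf A_K)^{\rm Br}$.*

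The geometric core is the following theorem. Here $B_1$ denotes one-cycles modulo algebraic equivalence. Prepared models are defined in §2. Their sections are the sections of $\mathcal X$ with prescribed jets of high order at a finite set of places containing all the bad ones. Stable components, defined in §4, are connected components of the space of sections, taken after inverting the attachment of rational curves.

**Theorem D.** *Over any algebraically closed field, the stable components of the space of sections of a prepared model form a nonempty torsor under a quotient of $B_1(\bar X)$.*

We do not prove the conjecture over a fixed global field. The bound $p_0$ depends on the height of $X$, and our proof does not make it effective.

### Inputs and method

Besides standard facts, we use three results.

**(KS)** [KS, Thm. 16]. On an SRC variety of dimension at least 3 over a perfect field, there is a geometrically irreducible family of smooth very free rational curves through any given finite étale subscheme.

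**(MB)** [MB, Thm. 1.3]. Let $Z$ be a smooth geometrically irreducible variety over a global field $K_0$. For finitely many places $v$, let $L_v/K_{0,v}$ be finite Galois and let $\Omega_v\subset Z(L_v)$ be nonempty, open and Galois stable. Then $Z$ has a separable closed point all of whose $v$-adic conjugates lie in $\Omega_v$, for each of these $v$.

**(TX)** [TX, Thms. 1.6 and 1.7, with Poincaré duality]. Let $F$ be SRC over an algebraically closed field in which $m$ is invertible. Then $H^2(F,\mu_m)\to\operatorname{Hom}(B_1(F),\mathbb Z/m)$ is bijective.

The last result is from a recent preprint. It is used only in §8, and only at primes dividing the torsion order. Theorem D does not depend on it, nor does Theorem A for geometrically rational varieties.

The method is as follows. By (MB), two sections become connected on a finite cover of $B$. We degenerate that cover to a union of copies of $B$, an idea from [GHS, dJS]. The degeneration may destroy the prescribed jets. We restore them by a version, with parameters, of the local-to-global idea of Roth and Starr [RS]. Passing from connected to irreducible families by attaching free curves follows ideas of [KS, KT].

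## 2. Prepared models

We twice use the following remark. A normal irreducible stack of finite type over a field is geometrically irreducible if it receives a morphism from a geometrically irreducible variety. Indeed, its geometric components are disjoint and conjugate, and one of them is Galois stable.

**Lemma 2.1.** *Let $X$ be SRC over any field $K$. The smooth scheme of very free maps $\mathbb P^1\to X$ has a geometrically irreducible component $H$ such that:*

(a) *the 1-jet evaluation $H\to T_X$ at $0$ is smooth and surjective;*

(b) *the map $H\to X\times X$, $h\mapsto(h(0),h(1))$, has geometrically irreducible generic fibre.*

*Proof.* Let $E$ be the perfect closure of $K(X\times X)$, with generic points $\eta_1,\eta_2\in X(E)$. Applying (KS) to $X\times\mathbb P^2$ gives a geometrically irreducible family $G_0$ of very free curves from $\eta_1$ to $\eta_2$.

Every $y\in X(\bar K)$ lies on a very free curve of degree bounded independently of $y$ [Ko, IV.3.9]. Composing with $u\mapsto u^2$ gives a map $h$ with $h(0)=y$, $h'(0)=0$ and $H^1(h^*T_X(-3))=0$. Over $\bar E$ we can therefore also arrange $h(\infty)=\eta_1$. Let $G_1,\dots,G_r$ be the components over $\bar E$ of the scheme of very free maps that satisfy this degree bound and send $\infty$ to $\eta_1$.

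Consider the trees formed by a component contracted to $\eta_1$, with one curve from each of $G_0,\dots,G_r$ attached. They form an irreducible Galois-stable family of smooth points of the stack of stable maps through $(\eta_1,\eta_2)$. Their smoothings determine a component $H$ satisfying (b).

A tree containing $h$ can be smoothed keeping the 1-jet of $h$ at $0$. So the image of $H\to T_X$ contains the zero section. This map is smooth by very freeness, and its image is stable under scaling. This proves (a). ∎

Return to $K=k(B)$. Choose a finite set $S\subset B$, with complement $B^\circ$, such that $\mathcal X^\circ=\mathcal X|_{B^\circ}$ is smooth over $B^\circ$. Require also that $H$ extend to a component $\mathcal H$ of the relative scheme of very free maps satisfying (a) on every fibre.

A *tooth* is a member of $\mathcal H$. A *bridge* is a two-pointed stable map in the closure of $\mathcal H$ over $B^\circ$. By (b) and Zariski's connectedness theorem:

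> (2) The stack of bridges is proper over $\mathcal X^\circ\times_{B^\circ}\mathcal X^\circ$, with nonempty geometrically connected fibres.

Letting the two markings collide gives *trivial bridges*. These consist of a contracted component carrying both markings and one tooth.

Fix $x_v\in X(K_v)$ for $v\in S$ and a divisor $\mathfrak d=\sum_{v\in S} M_vv$ with all $M_v>0$. Let $\mathcal Y\to\mathcal X$ be the dilatation along the jet $x|_{\mathfrak d}$. This is the open part of the blow-up of the jet on which an equation of $\mathfrak d$ generates the exceptional ideal. It is affine over $\mathcal X$ and equals $\mathcal X^\circ$ over $B^\circ$. Its points in a flat $B$-scheme are the points of $\mathcal X$ congruent to $x$ modulo $\mathfrak d$.

**Lemma 2.2.** *If the $M_v$ are large, then:*

(i) *$\mathcal Y\to B$ is smooth, and its fibres over $S$ are affine spaces.*

(ii) *Let $v\in S$, and let $L\supset K$ be an algebraically closed valued field extending $v$. For any $y_0,y_1\in\mathcal Y(\mathcal O_L)$ there is $h\in H(L)$ with $h(0)=y_0$, $h(1)=y_1$ and $h(\mathcal O_L)\subset\mathcal Y(\mathcal O_L)$.*

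*Proof.* Let $z$ be a uniformizer at $v$, and put $M=M_v$. Choose affine coordinates $(\xi,\eta)$ over $\mathcal O_v$ in which $x_v=0$ and the tangent space is $\eta=0$. For some $e$, the ideal of $X$ contains integral polynomials $z^e\eta_j+(\text{terms of degree}\ge2)$. In the coordinates $(\xi',\eta')=z^{-M}(\xi,\eta)$, these give equations $\eta'_j+z^{M-e}(\cdots)=0$. This proves (i).

By quantifier elimination for algebraically closed valued fields, (ii) does not depend on $L$. So assume $L$ complete. For large $M$, the map $\xi$ identifies $\mathcal Y(\mathcal O_L)$ with the polydisc of radius $r=|z^M|$. By Lemma 2.1(a) there are $\rho>0$ and an analytic family $h_{a,b}\in H(L)$, both independent of $M$, such that
$$\xi(h_{a,b}(u))=a+bu+u^2G(a,b,u)\qquad(|a|,|b|,|u|\le\rho)$$
with $G$ bounded.

Take $\varepsilon$ with $|\varepsilon|=r/\rho$. For small $r$ and $|a|,|a'|\le r$, the equation
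$$b=(a'-a)/\varepsilon-\varepsilon G(a,b,\varepsilon)$$
has a solution with $|b|\le\rho$, by contraction. Then $u\mapsto h_{a,b}(\varepsilon u)$ joins $a$ to $a'$. It maps the unit disc into the polydisc, because the quadratic term is $O(r^2)$. ∎

We call $\mathcal Y$, with these data and properties, a *prepared model*. We allow $S=\varnothing$ and $\mathcal Y=B\times F$.

Prepared models remain prepared under extension of $k$ and under finite base change $C\to B$. They also remain prepared at general closed points after spreading out over a finitely generated ring. For (ii), this holds because quantifier elimination reduces it to conditions on the valuations of finitely many elements of $K$.

## 3. Attaching teeth

In §§3–7 the field $k$ is algebraically closed. A *tree* is a map from a connected nodal curve of genus $0$ to a fibre of $\mathcal X^\circ$.

Let $\mathcal Z\to\mathbb S$ be a smooth separated morphism of smooth varieties. Assume that over a dense open set $\mathbb S^\circ$ it is the pullback of $\mathcal X^\circ$ by a dominant map to $B^\circ$, and that its other fibres are affine. We consider two cases.

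- **(I)** $\mathbb S=C$ is a smooth projective curve.
- **(II)** $\mathbb S$ is a surface, and $C$ runs through an open subset of its Hilbert scheme. Each $C$ is connected, nodal and projective, with nodes and generic points in $\mathbb S^\circ$. Every component $C_i$ satisfies $K_{\mathbb S}\cdot C_i\le-2$.

A *stable section* is a stable map $f:D\to\mathcal Z$ whose projection to $\mathbb S$ stabilizes to the inclusion of such a curve $C$. Thus $D\to C$ contracts some trees, and $\omega_D$ pushes forward to $\omega_C$. The components that are not contracted form the *handle*. Stable sections form an open substack $\mathcal M$ of the stack of stable maps.

Let $o\in D$ be a smooth point. By Serre duality, the obstruction space for deforming $f$ with $f(o)$ fixed is dual to the kernel of
$$df:H^0(f^*\Omega_{\mathcal Z}\otimes\omega_D(o))\longrightarrow H^0(\Omega_D\otimes\omega_D(o)).$$
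Omitting $o$ gives the usual obstruction space. A node is smoothed by some first-order deformation exactly when the torsion section at that node is not in the image of $df$.

Call $f$ *good* if it is unobstructed, and the general member of its component has smooth domain and is unobstructed with one point fixed. We write $f+A$ for $f$ with a finite set $A$ of teeth attached at distinct smooth points.

**Lemma 3.1.**

(a) *For every $f$, some $f+A$ is good. The attaching points can be chosen outside any given finite set.*

(b) *Attaching a free vertical rational curve at a smooth point preserves being unobstructed and being good.*

(c) *A tree with a marked smooth point, after teeth are attached, deforms in its fibre to a free rational curve, with the image of the marked point fixed.*

*Proof.* (a) Choose a general point $o$ of the handle, and put $\Phi=H^0(f^*\Omega_{\mathcal Z}\otimes\omega_D(o))$. A smooth point $q$ and a vertical tangent vector $\xi$ at $f(q)$ define a linear form on $\Phi$, up to a scalar. The common kernel of these forms is
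$$\Phi_0=H^0(C,\Omega_{\mathbb S}\otimes\omega_C(o)).$$
Choose finitely many pairs $(q_j,\xi_j)$, with distinct $q_j$, which cut out $\Phi_0$ even when any one of them is omitted. Attach at $q_j$ a tooth with tangent vector $\xi_j$, and call the result $f':D'\to\mathcal Z$.

It suffices to show that if $\varphi\in H^0(f'^*\Omega_{\mathcal Z}\otimes\omega_{D'}(o))$ and $df'(\varphi)$ vanishes outside one node, then $\varphi=0$.

On a tooth, $f'^*T_{\mathcal Z}$ is globally generated and $\omega_{D'}$ has degree $-1$. So $\varphi$ vanishes on the teeth and belongs to $\Phi$. Write the node $q_j$ as $uw=0$, with $u$ a coordinate on $D$. If $df'(\varphi)$ vanishes there, so does the coefficient of the torsion form $u\,dw$, and this coefficient is $\varphi(q_j)(\xi_j)$. Hence $\varphi\in\Phi_0$.

Moreover, $\varphi$ is generically conormal to $C$. In case (I) it is therefore zero. In case (II), its residue at a node of $C$ is conormal to both branches, so it vanishes. On the normalization of each $C_i$, the section $\varphi$ is then a section of $\omega_{\mathbb S}$ with at most one simple pole. It vanishes for degree reasons.

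(b) Suppose $df'(\varphi)$ vanishes outside the new node. Then $\varphi$ vanishes on the new component and restricts to an element of $\ker df$, so it is zero. Thus the new curve is unobstructed and its new node can be smoothed. Free curves deform along with $f$. For goodness, apply the same argument, with a point fixed, to a general deformation of $f$.

(c) Repeat the proof of (a) with $\mathbb S$ a point and $o$ the marked point. ∎

Let $\Pi$ be the set of components of the smooth open substack of good stable sections. For $M\in\Pi$, the universal curve over $M$ is irreducible and dominates $\mathcal X$. The evaluation $\mathcal H\to\mathcal X^\circ$ is smooth with geometrically irreducible generic fibre. So members of $M$ with one tooth attached form an irreducible family. This defines a map $\theta:\Pi\to\Pi$. Let $\Pi[\theta^{-1}]$ be the direct limit along $\theta$.

**Lemma 3.2.** *For $f+A$ good, the element*
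$$I(f)=\theta^{-|A|}[f+A]\in\Pi[\theta^{-1}]$$
*is independent of $A$ and locally constant on $\mathcal M$. Attaching a tooth replaces $I(f)$ by $\theta I(f)$.*

*Proof.* Two choices $A,A'$ with disjoint attaching points are compared through $f+A+A'$. Two arbitrary choices are compared with a third that is disjoint from both. Local constancy holds because teeth deform along with $f$. The last assertion follows from the definition. ∎

### Weak equivalence

Let $U$ be a normal integral noetherian scheme, $\mathcal B\to U$ a family of smooth projective curves, and $\Delta\subset\mathcal B$ a relative divisor. Let $\mathcal Y'\to\mathcal B$ be smooth, separated and of finite type, with affine fibres over $\Delta$. Assume that off $\Delta$ it is projective and carries a family of teeth satisfying Lemma 2.1(a).

Let $\operatorname{Wk}(\mathcal Y'/U)$ be the set of connected components of the relative stack of stable sections, modulo identifying each stable section with its handle. Sections with the same class are *weakly equivalent*. For a prepared model over $k$ we write $\operatorname{Wk}(\mathcal Y)$.

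Stable reduction gives the following fact.

> (3) Let $T\to U$ be a smooth connected curve. A rational section $\mathcal B_T\dashrightarrow\mathcal Y'$ that is regular along $\Delta_T$ extends, after a finite cover of $T$, to a family of stable sections. In particular, its restrictions to the fibres are weakly equivalent.

**Lemma 3.3.** *Let $U^0$ be a dense open subset of $U$, or its generic point. Then $\operatorname{Wk}(\mathcal Y'/U^0)\to\operatorname{Wk}(\mathcal Y'/U)$ is bijective.*

*Proof.* The unobstructed locus is smooth over $U$, hence normal. Each of its connected components is therefore irreducible and dominates $U$, and so determines an element of $\operatorname{Wk}(\mathcal Y'/U^0)$. For a stable section $f$, let $\gamma(f)$ be the element determined in this way by an unobstructed $f+A$.

Attaching further free curves does not change this element, because they deform along with $f+A$. As in Lemma 3.2, $\gamma$ is therefore well defined and locally constant. By Lemma 3.1(c), after adding teeth we can deform all the trees of $f$ to free curves without moving the handle. So $\gamma$ has the same value on $f$ and on its handle. It is the required inverse. ∎

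## 4. Stable components

Let $\mathcal Y$ be a prepared model, and let $\Sigma$ be the set of connected components of its stack of stable sections.

Let $R$ be a tree over $b\in B^\circ$, possibly constant. Given $f$, join a point of $f$ over $b$ to a point of $R$ by a bridge. By (2), the possible choices form a proper connected family. We obtain an operator $\tau_R:\Sigma\to\Sigma$, which is constant as $R$ varies in a connected family. These operators commute.

For constant $R$, the operator attaches a tooth, and we again call it $\theta$. Using a trivial bridge at the point of attachment gives
$$\tau_R[f]=\theta[f\cup R],\qquad \tau_R\tau_{R'}=\theta\,\tau_{R\cup R'},$$
whenever the curves meet and are glued at one point.

The set $\mathcal P$ of *stable components* is obtained from $\Sigma$ by inverting all the $\tau_R$. Let $\mathcal A$ be the abelian group of permutations of $\mathcal P$ generated by the elements $[R]=\tau_R\theta^{-1}$. In additive notation,
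$$[f\cup R]=[f]+[R],\qquad [R\cup R']=[R]+[R'].$$
A tooth has class $\theta$, so every $\tau_R$ lies in $\mathcal A$. Consequently:

> (4) If $\operatorname{Wk}(\mathcal Y)$ is a single point, then $\mathcal P$ is a torsor under $\mathcal A$.

For an SRC variety $F$ over an algebraically closed field, let $V(F)$ be the free abelian group on its rational curves, modulo differences of cycles of trees in connected families. The class $[R]$ depends only on the cycle of $R$, since the stack of genus-zero stable maps to $\mathbb P^1$ of a given degree is connected. Spreading out and specializing trees therefore defines a homomorphism
$$V(\bar X)\longrightarrow\mathcal A. \tag{5}$$
It is surjective by Lemma 3.1(c), because free curves deform to the geometric generic fibre.

**Lemma 4.1.** *Suppose the prepared model is defined over a perfect field $k_0$ with $\bar k_0=k$. If $\mathcal P$ has a Galois-fixed element, then the scheme of sections of $\mathcal Y$ contains a geometrically irreducible $k_0$-variety.*

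*Proof.* All our constructions are Galois equivariant, and all Galois orbits are finite. Write the fixed element as $\mu^{-1}\sigma$, with $\sigma\in\Sigma$ and $\mu$ a product of operators. Multiplying by the conjugates of $\mu$, we may assume that $\mu$ is invariant. Then some product $\mu'$ of operators identifies all the conjugates of $\sigma$, and we may take $\mu'$ invariant too. So $\mu'\sigma\in\Sigma$ is fixed.

Choose $f$ in this connected component, with $f+A$ good. By Lemma 3.2, the component $\theta^r[f+A]\in\Pi$ is fixed for large $r$. Its open subset of sections with smooth domain is the required variety. ∎

## 5. Splitting a cover

A *splitting family* for $\mathcal Y$ consists of:

- a normal variety $W$ and a family of nodal curves $\mathcal C\to W$ that is finite and flat over $B\times W$;
- a family of stable maps $f_w$ to $\mathcal X\times_B\mathcal C_w$ whose projections to $\mathcal C_w$ stabilize to the identity, the general $f_w$ being a section of $\mathcal Y\times_B\mathcal C_w$;
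- a nonempty connected closed subset $W_0\subset W$ over which $\mathcal C$ is a fixed union $C_0$ of copies of $B$, with no nodes over $S$.

Special members $f_w$ may have vertical components over $S$.

**Proposition 5.1.** *Let $\pi:C\to B$ be finite and separable, with $C$ smooth and connected.*

(a) *Let $s_0,s_1$ be sections of $\mathcal Y$, and assume that the fibre of $H\to X$ over $s_0\in X(K)$ is geometrically irreducible. Suppose that $\pi^*s_0\cup E_0$ and $\pi^*s_1\cup E_1$ lie in one connected family of stable sections of $\mathcal Y\times_BC$, where the $E_i$ are unions of trees. Then there are a splitting family, points $w_0,w_1\in W_0$ and an integer $r$ such that $f_{w_i}$ is the pullback of $s_i$ to $C_0$ with $E_i$ and $r$ teeth attached.*

(b) *If $\mathcal Y\times_BC$ has a section, then a splitting family exists.*

*Proof.* (a) **The family of covers.** Let $Q\subset C$ be the set of attaching points of $E_0$ and $E_1$, and let $d=\deg\pi$. Take a line bundle $\mathcal L$ of large degree on $B$.

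A general section of $\pi^*\mathcal L$ maps $C$ birationally onto a nodal curve $C'$ in the total space of $\mathcal L$, with no nodes over $S\cup\pi(Q)$. Indeed, a tangency or a triple point imposes two conditions on a one-dimensional family of tuples of points. Failure to be an embedding along one of the finitely many special or ramified fibres imposes one condition.

Let $\mathbb S$ be the blow-up of the total space at the images of $Q$. Consider the affine space of curves
$$y^d+a_1y^{d-1}+\dots+a_d=0,\qquad a_j\in H^0(\mathcal L^j),$$
that pass through these points. Let $P$ be the open subset of nodal curves that are smooth at these points and over $S$. Taking strict transforms identifies $P$ with an open subset of the Hilbert scheme of $\mathbb S$.

The canonical bundle of the total space is pulled back from $\omega_B\otimes\mathcal L^{-1}$. So for $\deg\mathcal L$ large we are in case (II), with $\mathcal Z=\mathbb S\times_B\mathcal Y$. The variety $P$ is smooth and irreducible and contains $C'$. It also contains a curve
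$$C_0=\Big\{\prod_j(y-b_j)=0\Big\},$$
where the $b_j\in H^0(\mathcal L)$ are general subject to interpolating the images of $Q$.

For $\lambda\in P$, let $f_{i,\lambda}\in\mathcal M$ be the pullback of $s_i$ to $C_\lambda$, with $E_i$ attached at the points of $Q$.

**Connecting the two sections.** Given a stable section over $C$, insert a bridge between its two branches over each node of $C'$. By (2), the choices form a proper family with connected fibres. So a connected family over $C$ gives a connected family over $C'$.

At the two given members we may use trivial bridges, and then slide their teeth off the nodes. Thus $f_{0,C'}$ and $f_{1,C'}$ become connected after equally many teeth are attached to each. By Lemma 3.2 and the connectedness of $P$,
$$I(f_{0,C_0})=I(f_{0,C'})=I(f_{1,C'})=I(f_{1,C_0}).$$
Hence there are sets $A_0,A_1$ of $r$ teeth each such that $f_{0,C_0}+A_0$ and $f_{1,C_0}+A_1$ lie in one good component $M$.

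**Irreducibility over $P$.** Keep the teeth of $A_0$ that lie on $E_0$ fixed. Let $\lambda$ vary, and let the remaining teeth vary freely along $C_\lambda$. The resulting parameter space is smooth over $P$. Its generic fibre is geometrically irreducible, because the general $C_\lambda$ is smooth and connected and by the hypothesis on $s_0$. A dense open subset of it maps to $M$. By the remark opening §2, the map $M\to P$ has geometrically irreducible generic fibre.

**Compactification.** Let $\bar M$ be the closure of the image of $M$ in the corresponding stack of stable maps to $\mathbb S\times_B\mathcal X$. It is proper over $P$. By Chow's lemma for stacks [Ol], there is a proper surjection $W\to\bar M$ from a normal variety. Let $W\to P'\to P$ be the Stein factorization. Let $W_0$ be the fibre of $W$ over a point of $P'$ above $C_0$; it is connected.

Since $P$ is normal, $P'\to P$ is universally open. So every component of $\bar M\times_PP'$ dominates $\bar M$. This fibre product has irreducible generic fibre over $P'$, hence is irreducible, and $W$ maps onto it. Therefore $W_0$ maps onto the whole fibre of $\bar M$ over $C_0$. This gives $w_0$ and $w_1$.

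(b) Construct $P$ with $Q=\varnothing$. Insert bridges at the nodes of $C'$ and apply Lemma 3.1. This gives a section over a smooth $C_\lambda$. Applying Lemma 3.1 in case (I) to $C_\lambda$ gives a section $g$ with $H^1(g^*T_{\mathcal Y/B})=0$. This section deforms with $\lambda$, so it lies in an irreducible family dominating $P$. Compactify that family as above. ∎

## 6. Restoring the jets

**Lemma 6.1.** *Let $O$ be a noetherian ring, $\delta\in O$ a nonzerodivisor, and $\hat O$ the $\delta$-adic completion. Let*
$$V=\operatorname{Spec}O[1/\delta][x,y]/(P_1,\dots,P_r),\qquad y=(y_1,\dots,y_r),$$
*where $x$ is a further tuple of variables and $\det(\partial P/\partial y)$ is invertible on $V$. Let $\sigma\in V(\hat O[1/\delta])$ and $g_1,\dots,g_l\in\mathcal O(V)$. Then there is a smooth affine $O$-scheme $\mathcal V$ with $\mathcal V[1/\delta]=V$ such that*
$$\sigma\in\mathcal V(\hat O),\qquad g_j-g_j(\sigma)\in\mathcal O(\mathcal V)\otimes_O\hat O\quad\text{for all }j.$$

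*Proof.* Put $J=(\partial P/\partial y)(\sigma)$, and substitute
$$x=x(\sigma)+\delta^{2e}\xi,\qquad y=y(\sigma)+\delta^e\eta.$$
For large $e$, Taylor expansion shows that $\delta^{-e}J^{-1}P$ has coefficients in $\hat O$ and is congruent to $\eta$ modulo $\delta$. Each $g_j-g_j(\sigma)$ then also has coefficients in $\hat O$. The equations $\delta^{-e}J^{-1}P=0$ define a smooth $\hat O$-model. Formal gluing [St, Tag 05ES] descends it to $O$, and smoothness descends along $O\to\hat O\times O[1/\delta]$. ∎

**Proposition 6.2.** *Given a splitting family, fix one copy $B\subset C_0$. For $w\in W_0$, let $h_w$ be the section of $\mathcal X$ given by the handle of $f_w$ on this copy. Then there is an element $c\in\operatorname{Wk}(\mathcal Y)$ with the following property: whenever $f_w$ has no vertical component over $S$, the section $h_w$ is a section of $\mathcal Y$ and has class $c$.*

*Proof.* If $S=\varnothing$, this follows from (3). Assume $S\ne\varnothing$. The family defines a rational map $\sigma:\mathcal C\dashrightarrow\mathcal X$, which is regular at the generic points of all fibres.

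**Charts.** A *chart* consists of the following data.

- A connected étale $W$-scheme $U$.
- A relative divisor $\Delta\subset\mathcal C_U$, contained in the étale locus of $\mathcal C_U\to B\times U$ and lying on the chosen copy of $B$ over $W_0$. It maps isomorphically onto a divisor whose support contains $S\times U$, and we identify it with this image.
- A smooth separated model $\mathcal Y'\to B\times U$, equal to $\mathcal X\times U$ off $\Delta$, with an affine open subset containing the preimage of $\Delta$.

Let $U^0\subset U$ be the dense open set of points $u$ such that $\sigma$ is a morphism to $\mathcal Y$ along $S\times\{u\}\subset\Delta$. We require:

- (C1) $\sigma:\mathcal C_U\dashrightarrow\mathcal Y'$ is regular along $\Delta$;
- (C2) $\mathcal Y'\dashrightarrow\mathcal Y$ is regular above $S\times U^0$.

Since $U$ is normal, Lemma 3.3 applies. Together with (C2) and (3), it gives a map
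$$\operatorname{Wk}(\mathcal Y'/U)\cong\operatorname{Wk}(\mathcal Y'/U^0)\longrightarrow\operatorname{Wk}(\mathcal Y). \tag{6}$$
For $u\in U(k)$ over $W_0$, condition (C1) makes $h_u$ a section of $\mathcal Y'_u$. Let $c(u)$ be its image under (6). By (C1) and (3), $c(u)$ is locally constant on $U\times_WW_0$.

**Existence of charts.** Fix $w\in W_0(k)$ and an étale neighbourhood $U$ of $w$. Let $\zeta\in\mathcal X\times U$ be the generic point of $h_w$. Suppose we are given a finite set $E\subset B$ of smooth points of $C_0$, containing $S$, and finitely many rational functions $g_j$ on $\mathcal X\times U$ that are regular at $\zeta$.

Choose an affine neighbourhood $V_0$ of $\zeta$ on which the $g_j$ are regular, and which is standard smooth over an affine open subset of $B^\circ\times U$. Let $\Theta\subset\mathcal C_U$ be the closed set where $\sigma$ is not a morphism into $V_0$. It does not contain the chosen component of the fibre over $w$.

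At each point of $E\times\{w\}$, choose a local function that vanishes at the point and on $\Theta$, but not identically on the fibre. After étale localization of $U$, the parts of their zero loci through these points form a divisor $\Delta$ that is finite and flat over $U$ and embeds in $B\times U$.

Shrinking $U$, write $\Delta=\{\delta=0\}$ in a small affine neighbourhood $\operatorname{Spec}O\subset B\times U$. The completions of $\mathcal C_U$ and $B\times U$ along $\Delta$ agree. So $\sigma$ defines a point of $V(\hat O[1/\delta])$, where $V$ is the restriction of $V_0$ to $O[1/\delta]$.

Apply Lemma 6.1, and glue $\mathcal V$ along $V$ to the part of $\mathcal X\times U$ off $\Delta$. The resulting model $\mathcal Y'$ satisfies (C1). By faithful flatness of completion, it also has the following property.

> (7) If $g_j\circ\sigma$ is regular at a point of $\Delta$, then $g_j$ is regular on $\mathcal Y'$ above that point.

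Since $\mathcal Y$ is affine over $B\times\mathbb P^N$, it has an affine open subset containing both its fibres over $S$ and the generic point of $h_w$. Include generators of the coordinate ring of this open set among the $g_j$. Then (7) gives (C2).

**Independence of the chart.** The value $c(w)$ is unchanged by étale localization. So consider two charts $(\Delta_i,\mathcal Y'_i)$, $i=1,2$, over the same $U$. Construct a third chart as above, with the following choices:

- $E$ contains $\Delta_{1,w}\cup\Delta_{2,w}$;
- $V_0$ lies over the complement of $\Delta_1\cup\Delta_2$;
- the $g_j$ include generators for the distinguished affine open sets of $\mathcal Y'_1$ and $\mathcal Y'_2$.

After shrinking $U$, the support of $\Delta_3$ contains $\Delta_1\cup\Delta_2$. By (7), the map $\mathcal Y'_3\dashrightarrow\mathcal Y'_i$ is regular above $\Delta_i$. By (3), it induces a map on weak classes. This map is compatible with (6) and preserves $[h_w]$. So all three charts give the same value $c(w)$.

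**Conclusion.** The function $c$ is locally constant on the connected set $W_0$, hence constant. Suppose $f_w$ has no vertical component over $S$. Then $\sigma$ is regular along $S\times\{w\}$. It has the prescribed jet there, because this holds generically and $W$ is reduced. Hence $w\in U^0$ and $c(w)=[h_w]$. ∎

**Theorem 6.3.** *For every prepared model over an algebraically closed field, $\operatorname{Wk}(\mathcal Y)$ is a single point.*

*Proof.* First let $k=\bar{\mathbb F}_p$, so that all data descend to a global field.

Applying (MB) to $X$ gives a separable cover $C\to B$ over which $\mathcal Y$ has a section. By Propositions 5.1(b) and 6.2, $\operatorname{Wk}(\mathcal Y)$ is nonempty.

By Lemma 3.1, the sections in each weak class are Zariski dense in $X$. Given two classes, we can therefore choose representatives $s_0,s_1$ such that the fibres of $H$ over $s_0$ and over $(s_0,s_1)$ are geometrically irreducible.

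On the latter fibre, which is smooth, consider for each $v\in S$ the condition that $h$ map the closed unit disc into $\mathcal Y(\mathcal O_{\bar K_v})$. This condition is open and Galois stable. By Lemma 2.2(ii) it is satisfied at some point, and by smoothness at some separable point.

By (MB), there are a separable cover $\pi:C\to B$ and a map $h\in H(k(C))$ from $s_0$ to $s_1$ satisfying this condition at every place above $S$. The rational section $C\times\mathbb A^1\dashrightarrow\mathcal Y$ defined by $h$ is then regular above $S$. Indeed, its affine coordinates there are rational functions bounded by $1$ on the closed unit disc.

By (3), the hypothesis of Proposition 5.1(a) holds. Proposition 6.2, applied at $w_0$ and $w_1$, gives $[s_0]=[s_1]$.

For general $k$, spread out the model, together with any two given sections, over a normal finitely generated subring $R\subset k$ whose closed geometric fibres are prepared. By the first case and Lemma 3.3, the set $\operatorname{Wk}(\mathcal Y/\operatorname{Frac}R)$ is nonempty, and the two sections have the same class in it. Their geometric weak classes are thus Galois conjugate. Both are Galois fixed, so they are equal. ∎

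## 7. Algebraic equivalence

Surjectivity in the next proposition is due to Tian and Zong [TZ].

**Proposition 7.1.** *For $F$ SRC over an algebraically closed field, $V(F)\to B_1(F)$ is an isomorphism.*

*Proof.* We repeatedly use conservation of cycles. In a one-parameter family of stable maps, the cycle of a special fibre is the sum of the stable limits of the normalized components of the geometric generic fibre.

Fix a general point $y\in F$. For a smooth connected projective curve $C$, let $\mathcal P_C$ and $\mathcal A_C$ be the objects attached to the model $C\times F$. We claim that the surjection $V(F)\to\mathcal A_C$ is injective.

Suppose $\alpha$ acts trivially. By the definition of $\mathcal P_C$, some $y\cup E_0$ and $y\cup E_1$ lie in one connected family, where $[E_0]-[E_1]=\alpha$ in $V(F)$. Apply Proposition 5.1(a) to a separable map $C\to\mathbb P^1$. Over $W_0$ all components of the curves are rational. By conservation of cycles, their total class in $V(F)$ is constant on $W_0$. Comparing $w_0$ and $w_1$ gives $\alpha=0$, which proves the claim.

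By Theorem 6.3 and (4), each map $g:C\to F$ now determines a unique $\nu(g)\in V(F)$ with
$$[g]=[y]+\nu(g)\quad\text{in }\mathcal P_C.$$
The image of $\nu(g)$ in $B_1(F)$ is $g_*[C]$. If $g$ is constant, then $\nu(g)=0$. If $C=\mathbb P^1$, then $\nu(g)$ is the class of $g$. Extend $\nu$ additively to nodal curves.

By conservation of cycles, $\nu$ is constant in connected families of stable sections over a fixed nodal curve. It has two further properties.

*It is compatible with finite covers.* Let $\pi:C'\to C$ be finite. Pulling back a degenerating family of sections multiplies the image in $F$ of its limiting vertical cycle by $\deg\pi$. So $\nu(g\pi)-(\deg\pi)\nu(g)$ depends only on the weak class of $g$. By Theorem 6.3 it is zero. Hence $\nu$ defines a homomorphism on one-cycles.

*It is constant in families.* Let $\mathcal D\to T$ be a family of nodal curves over a smooth connected curve, with smooth connected geometric generic fibre, and let $g:\mathcal D\to F$ be a morphism. By Theorem 6.3 over $\overline{k(T)}$, some $g_\eta\cup E_1$ is connected to some $y\cup E_0$ through stable sections over $\mathcal D_\eta$.

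After a finite cover of $T$, this connected family is defined over $k(T)$. Its closure in the relative stack of stable sections is proper over $T$, and has connected fibres by Zariski's theorem. Therefore
$$\nu(g_u)=[E_{0,u}]-[E_{1,u}]\qquad(u\in T),$$
where the $E_{i,u}$ are the limit cycles. The right side is independent of $u$ in $V(F)$.

By stable reduction, differences of fibres of such families generate algebraic equivalence. So $\nu$ factors through $B_1(F)$, and it is the required inverse. ∎

**Proof of Theorem D.** Combine Theorem 6.3, statement (4), the surjection (5), and Proposition 7.1. ∎

## 8. Proof of Theorem A

Let $k$ be procyclic, and let $\phi$ be a topological generator of its absolute Galois group. Put $G=\operatorname{Aut}(\bar K/K)$, and let $\Lambda=B_1(\bar X)_G$ be the group of coinvariants. Cohomology with coefficients in $\mu_m$ is flat cohomology.

**Step 1: the group $\Lambda$.** In (1), let $D_i$ be the components of $D$, and let $\gamma_i$ be a general fibre of $\Gamma$ over $D_i$. Letting (1) act on one-cycles and on divisors gives
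$$tz=\sum_i(z\cdot D_i)\gamma_i\ \text{ in }B_1(\bar X),\qquad tL=\sum_i(L\cdot\gamma_i)D_i\ \text{ in }\operatorname{Pic}\bar X. \tag{8}$$
For the first formula, move $z$ so that it meets $D$ properly, and only at smooth points over which $\Gamma$ is flat.

Thus $t$ kills the numerically trivial classes in $B_1(\bar X)$. It follows that $\Lambda_{\rm tors}$ has finite exponent $e$. It also follows that an element of $\Lambda$ of degree zero on all of $\operatorname{Pic}X$ is torsion.

Put $m=e$ if $X$ is tame. Otherwise let $m$ be the prime-to-$p$ part of $e$.

**Step 2: characters come from cohomology.** We claim that there are finitely many characters $\chi:\Lambda\to\mathbb Z/m$, and that each is induced by a class $\beta_\chi\in H^2(X,\mu_m)$. We may treat each prime power $\ell^a$ in $m$ separately.

If $\ell\nmid t$, then (8) identifies $\operatorname{Hom}(B_1(\bar X),\mathbb Z/\ell^a)$ with $\operatorname{Pic}(\bar X)/\ell^a$. Here $\operatorname{Pic}\bar X=\operatorname{Pic}X_{K^{\rm sep}}$, because $H^1(X,\mathcal O)=0$ [Go]. If $\ell\mid t$, then $\ell\ne p$, and (TX) identifies the same group with $H^2(\bar X,\mu_{\ell^a})$.

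In both cases the group is finite, and $\chi$ comes from an invariant class in $H^2(X_{K^{\rm sep}},\mu_{\ell^a})$. This class lifts to $X$ by the Hochschild–Serre spectral sequence. For $\ell\ne p$, use that $\bar X$ is simply connected and $\operatorname{cd}K\le2$. For $\ell=p$, use $\operatorname{cd}_pK\le1$.

**Step 3: using the Brauer–Manin condition.** The sequence
$$\operatorname{Br}K\to\bigoplus_v\operatorname{Br}K_v\to H^1(k,\mathbb Q/\mathbb Z)$$
is exact. This follows from Tsen's theorem and the divisor sequence of $B_{\bar k}$, since divisible modules have no cohomology in degrees at least $2$ over $k$.

As $x\in X(\mathbf A_K)^{\rm Br}$, we can therefore subtract from each $\beta_\chi$ a class coming from $K$, so that $\beta_\chi(x_v)=0$ for all $v$. This may replace $\mu_m$ by $\mu_{m'}$ for a multiple $m'$ of $m$. It does not change the character $\chi$, now viewed with values in $\mathbb Z/m'$.

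Enlarge $\mathfrak d$ so that it defines a prepared model $\mathcal Y$. We claim that, for $\mathfrak d$ large enough, every $\beta_\chi$ extends to $H^2(\mathcal Y,\mu_{m'})$.

First choose $S$ so that the associated Brauer classes extend to $\mathcal X^\circ$. For $v\in S$, each class vanishes at $x_v$, and hence on a pointed étale neighbourhood of $x_v$ in $X_{K_v}$. By the inverse function theorem, a small polydisc around $x_v$ lifts to this neighbourhood. So for large $M_v$, the class vanishes over the completion of $K(X)$ at the generic point of $\mathcal Y_v$. In particular it is unramified there.

By purity [Če], the Brauer class extends to $\mathcal Y$. The claim follows from the Kummer sequence, since $\operatorname{Pic}\mathcal Y\to\operatorname{Pic}X$ is surjective.

**Step 4: a fixed stable component.** Let $\mathcal P$ and $\mathcal A$ be attached to $\mathcal Y_{\bar k}$. By Theorem D, we can choose $\sigma\in\mathcal P$ and write $\phi\sigma=\sigma+z$ with $z\in B_1(\bar X)$.

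The class $\beta_\chi$ has a degree in $\mathbb Z/m'$ on each proper curve mapping to $\mathcal Y_{\bar k}$. This degree is constant in families. Indeed, on a regular surface fibred in proper curves, the class comes from a line bundle étale locally on the base [Gr, §3].

The degree therefore defines a Galois-invariant function on $\mathcal P$, which translation by $z$ changes by $\chi(z)$. Hence $\chi(z)=0$ for all $\chi$. The same argument with line bundles shows that $z$ has degree zero on $\operatorname{Pic}X$. By Step 1, the image of $z$ in $\Lambda$ lies in
$$m\Lambda\cap\Lambda_{\rm tors}=m\Lambda_{\rm tors}.$$
So the image of $z$ in $\mathcal A/(\phi-1)\mathcal A$ is killed by $e/m$.

If $X$ is tame, then $e=m$. Thus $z=a-\phi a$ in $\mathcal A$ for some $a$, and $\sigma+a$ is Galois fixed.

Otherwise, suppose $\sigma$ is fixed by the open subgroup of index $p^br$, where $p\nmid r$, and put $\psi=\phi^{p^b}$. The element
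$$\psi\sigma-\sigma=(1+\phi+\dots+\phi^{p^b-1})z$$
is killed in $\mathcal A/(\psi-1)\mathcal A$ both by $r$ and by the $p$-power $e/m$. It is therefore zero there, and $\psi$ has a fixed point on $\mathcal P$.

In both cases Lemma 4.1 completes the proof. ∎

## 9. Rational points

**Proof of Corollary C.** By the Lang–Weil estimate, a geometrically irreducible variety over a finite field has points over all sufficiently large extensions. Over the fields in (2), every geometrically irreducible variety has a rational point. Apply Theorem A. ∎

**Proof of Theorem B.** Suppose there are counterexamples $(k_i,B_i,X_i,x_i,\mathfrak d_i)$ of complexity at most $c$, with $\operatorname{char}k_i\to\infty$. Let $k$ be a nonprincipal ultraproduct of the $k_i$. It is pseudo-finite of characteristic $0$.

The bounded equations define $B$ and $\mathfrak d$ over $k$, and a smooth projective variety $X$ over $K=k(B)$. This variety is rationally connected, because being SRC is an open condition in smooth projective families. Each closed point $v\in B$ comes from closed points $v_i\in B_i$, and the jets of the $x_{i,v_i}$ define a point $x_v\in X(K_v)$.

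We check that $x=(x_v)$ lies in the Brauer–Manin set. Given $\beta\in\operatorname{Br}X$, choose a prepared model $\mathcal Y$ for $x$ such that $\beta$ comes from $H^2(\mathcal X^\circ,\mu_m)$. For $v\in S$, its residue along $\mathcal Y_v$ is an element
$$\rho_v\in H^1(\mathbb A^n_{k(v)},\mathbb Z/m)=H^1(k(v),\mathbb Z/m).$$
The pairing of $\beta$ with any integral adelic point of $\mathcal Y$ is $\sum_{v\in S}\operatorname{Cor}\rho_v$.

These data are finitely presented, so they descend to $k_i$ for almost all $i$. For almost all $i$, the point $x_i$ is integral on $\mathcal Y_i$. Thus $\sum\operatorname{Cor}\rho_v$ is an ultraproduct of trivial $\mathbb Z/m$-torsors, and it vanishes.

By Corollary C(2), $X$ has a rational point congruent to $x$ modulo $\mathfrak d$. This point descends to $X_i$ for almost all $i$, a contradiction.

For Fano complete intersections of dimension at least $3$, argue in the same way starting from arbitrary adelic points. The limit $X$ is Fano in characteristic $0$, hence rationally connected. Its Brauer group comes from $K$ [PV, Appendix A], so the Brauer–Manin condition holds automatically. ∎

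**Remark.** In characteristic $0$, Theorem A has a converse. Suppose each $\operatorname{Sec}(x,\mathfrak d)$ contains a geometrically irreducible variety $T$. Reciprocity over $k(T)(B)$ shows that $\sum\operatorname{Cor}\rho_v$ vanishes over $k(T)$, and hence over $k$.

So over the geometric global fields $\mathbb C((t))(B)$ of [GL], the Brauer–Manin set of any rationally connected variety consists exactly of the adelic points approximated by geometrically irreducible families of sections. The further obstructions studied there arise because such families need not have points over $\mathbb C((t))$.
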